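\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[letterpaper,margin=1in]{geometry}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cW}{\mathcal{W}}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{teo}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[lemma]{Remark}

\title{Orientable flat manifolds of prime holonomy bound geometrically}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every closed orientable flat manifold whose holonomy group has prime order $p$ is the cusp section of a hyperbolic manifold with a single cusp, and that the latter can be taken orientable if the flat manifold does not have dimension $p$. This confirms a conjecture of Farrell and Zdravkovska for these manifolds, in all dimensions. More generally, a finite collection of flat torus bundles over the circle is the full set of cusp sections of a hyperbolic manifold whenever it bounds a torus bundle with finite monodromy over a compact connected surface. In each case the number of such hyperbolic manifolds grows super-exponentially with volume.
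\end{abstract}

\maketitle

\section{Introduction}

By a theorem of Hamrick and Royster \cite{HR}, every closed flat manifold is the boundary of a compact manifold. Flat manifolds enter hyperbolic geometry as cusp sections, and truncating a hyperbolic manifold with one cusp exhibits its cusp section as a boundary. Farrell and Zdravkovska \cite{FZ} conjectured that every flat manifold bounds in this way.

Flat manifolds will be closed and connected. Hyperbolic manifolds will be complete and of finite volume, but not necessarily orientable. Those in the statements of this section are connected. A flat manifold \emph{bounds geometrically} if it is diffeomorphic to the cusp section of a hyperbolic manifold with exactly one cusp. The same expression is used for hyperbolic manifolds that are totally geodesic boundaries. Chu and Kolpakov \cite{CK} showed that there are super-exponentially many of those in every dimension. Much less is known about the flat case.

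Every flat manifold is one of the cusp sections of some hyperbolic manifold, by the work of Long and Reid \cite{LR2} and McReynolds \cite{Mc}, but their constructions do not control the other cusps. Long and Reid \cite{LR1} also proved that the cusp section of an \emph{orientable} one-cusped $4$-manifold has integral $\eta$-invariant. This excludes the third-turn manifold, the flat $3$-manifold with holonomy $\Z/3$. The obstruction disappears if the curvature is only required to be pinched, as Ontaneda \cite{On} showed.

The first one-cusped hyperbolic $4$-manifolds were built by Kolpakov and Martelli \cite{KM}, with the $3$-torus as cusp section. Kolpakov and Slavich \cite{KS} then realised the half-turn manifold, again in an orientable $4$-manifold. Rizzi \cite{Ri} and Chen and Rizzi \cite{CR} constructed $4$-manifolds whose cusps are permuted transitively by isometries, and they record that no one-cusped manifold was known in dimension five or more. Stover \cite{St} proved that from dimension $30$ on there is not even a one-cusped arithmetic orbifold.

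Our constructions start from the following fact about arithmetic manifolds.

\begin{prop}\label{prop:slice}
Let $q_0$ be a positive definite integral quadratic form in $m\geq 1$ variables, and let $q=q_0+y^2+z^2-t^2$. The orbifold $\HH^{m+2}/O^+(q,\Z)$ has a finite manifold cover containing an embedded, possibly disconnected, totally geodesic hypersurface that meets every cusp.
\end{prop}

We cut along such hypersurfaces and glue the pieces in new ways, keeping track of both the number and the holonomy of the cusps. For $R\in\GL(m,\Z)$ of finite order, let $T_R$ be the mapping torus of $R$ acting on the $m$-torus. It is a flat $(m+1)$-manifold with holonomy group $\langle R\rangle$.

\begin{teo}\label{thm:bundles}
Let $m,k\geq 1$, let $D<\GL(m,\Z)$ be a finite group, and let $R_1,\dots,R_k\in D$.
\begin{enumerate}
\item If $R_1\cdots R_k$ is a product of squares in $D$, then there is a hyperbolic $(m+2)$-manifold $W$ with exactly $k$ cusps, whose sections are $T_{R_1},\dots,T_{R_k}$.
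\item Suppose moreover that every $R_i$ has determinant $1$, that $D$ contains an involution of determinant $-1$, and that $R_1\cdots R_k$ is a product of squares of elements of $D$ of determinant $-1$. Then $W$ can be taken orientable.
\end{enumerate}
\end{teo}

Commutators are products of squares. So the hypothesis of (1) says exactly that the union of the $T_{R_i}$ bounds a torus bundle with monodromy in $D$ over a compact connected surface. The theorem turns such a topological null-cobordism into a hyperbolic one. For example, $T_R$ bounds geometrically whenever $R$ has odd order, and two copies of any $T_R$ are the cusp sections of a two-cusped manifold. Our main application is to the flat manifolds of prime holonomy, which were classified by Charlap \cite{Ch}.

\begin{teo}\label{thm:prime}
Let $F$ be an orientable flat manifold whose holonomy group has prime order $p$. Then $F$ bounds geometrically. If $\dim F\neq p$, or if $5\leq p\leq 19$, then $F$ is the cusp section of an orientable one-cusped hyperbolic manifold.
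\end{teo}

Thus, for $p\leq 19$, the third-turn manifold of \cite{LR1} is the only orientable flat manifold with holonomy $\Z/p$, in any dimension, that is not the cusp section of an orientable one-cusped manifold. The manifolds that we construct are as numerous as the geometric boundaries of \cite{CK}.

\begin{teo}\label{thm:count}
In either case of Theorem~\ref{thm:bundles}, let $\omega(x)$ be the number of isometry classes of such manifolds $W$ of volume at most $x$. Then $\omega(x)\geq x^{cx}$ for some $c>0$ and all large $x$.
\end{teo}

\begin{rem}
For $m\geq 2$, an upper bound of the same form holds for all hyperbolic $(m+2)$-manifolds \cite{BGLM}. So $\omega(x)\asymp x^x$ in the notation of \cite{CK}.
\end{rem}

The description of cusps as cycles of toric slabs comes from \cite{KM}. We glue arithmetic pieces in the manner of Gromov and Piatetski-Shapiro \cite{GPS} and Agol \cite{AgS}. The pieces themselves are obtained from the theorems of Agol and Wise on special cube complexes.

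We do not settle the conjecture of Farrell and Zdravkovska in general. Every cusp section produced here is a torus bundle over the circle, and for a non-orientable $T_R$ our method needs two cusps. In Theorem~\ref{thm:prime}, orientability remains open for the manifolds of dimension $p\geq 23$ that come from non-principal ideals of the $p$-th cyclotomic ring.

\section{Constructing finite covers by coning off cusps}\label{sec:cone}

\subsection{Walls and systems}
Let $q$ be as in Proposition~\ref{prop:slice}, put $n=m+2$, and let $O$ be the group of rational isometries of the hyperboloid model of $\HH^n$. A \emph{rational point} is an isotropic rational line, and a \emph{wall} is a rational hyperplane. Two walls \emph{touch} if they meet or pass through a common rational point.

The letter $\Gamma$ will denote a finite-index subgroup of the level $3$ congruence subgroup of $O^+(q,\Z)$. Such a group is torsion-free and preserves orientation. Its parabolic points are the rational points, and the stabiliser $\Gamma_p\cong\Z^{n-1}$ of each consists of translations. The stabiliser $\Gamma_w$ of a wall acts on it with finite covolume.

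A \emph{system} for $\Gamma$ is a finite union $\cS$ of $\Gamma$-orbits of rational unit vectors such that
\[
\langle v,v'\rangle=1\quad\text{or}\quad |\langle v,v'\rangle|>1\qquad\text{for all }v,v'\in\cS .
\]
We identify $v$ with the co-oriented wall $v^\perp$. The walls of a system are disjoint, and those through a given rational point are parallel and equally co-oriented. They project to finitely many disjoint embedded co-oriented hypersurfaces of $\HH^n/\Gamma$, called \emph{faces}. A rational point, or a cusp, is \emph{on} $\cS$ if some wall of $\cS$ passes through it.

Let $v_0$ be the unit vector along the $y$-axis and $p_0$ an isotropic line in the $(z,t)$-plane. By Witt's theorem, $O$ is transitive on rational points, on rational unit vectors, and on the pairs consisting of a rational point and a rational unit vector orthogonal to it. In particular, every face has cusps.

\subsection{Results that we quote}
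We write \emph{virtually special} for virtually compact special.

\begin{teo}[Agol \cite{Ag}, Haglund and Wise \cite{HW}]\label{thm:agol}
A hyperbolic group that acts properly and cocompactly on a $\mathrm{CAT}(0)$ cube complex is virtually special. A virtually special hyperbolic group is residually finite and virtually torsion-free, and its quasiconvex subgroups are separable.
\end{teo}

\begin{teo}[Osin \cite{Os}]\label{thm:osin}
Let $G$ be hyperbolic relative to $H_1,\dots,H_s$. There is a finite set of non-trivial elements with the following property. If normal subgroups $L_i\lhd H_i$ avoid it, then each $H_i/L_i$ embeds in $G/\langle\!\langle L_1,\dots,L_s\rangle\!\rangle$, and this quotient is hyperbolic relative to the $H_i/L_i$.
\end{teo}

This applies to $\Gamma$ with its cusp groups, and to a hyperbolic group with a malnormal collection of quasiconvex subgroups \cite{Bo}.

\begin{teo}[Wise \cite{Wi}, see also \cite{AGM}]\label{thm:msqt}
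Let $H_1,\dots,H_s$ be a malnormal collection of quasiconvex subgroups of a virtually special hyperbolic group $G$. There are finite-index subgroups $\dot H_i\leq H_i$ such that $G/\langle\!\langle L_1,\dots,L_s\rangle\!\rangle$ is hyperbolic and virtually special whenever each $L_i$ is a finite-index normal subgroup of $H_i$ contained in $\dot H_i$.
\end{teo}

Fix $\delta\geq 1$ such that the following hold in every complete $\mathrm{CAT}(-1/2)$ space. Triangles are $\delta$-slim. If $\pi$ is the projection to a closed convex set, and if either $x'$ lies in that set or $d(\pi x,\pi x')>\delta$, then the geodesic $[x,x']$ passes within $\delta$ of $\pi x$.

\subsection{The coned-off space}
The metric in the next lemma is that of Mosher and Sageev \cite{MS} and Fujiwara and Manning \cite{FM}. Part (4) belongs to Wise's theory of fillings \cite{Wi}, from which we also borrow the idea of pairing opposite walls.

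\begin{lemma}[Cone Lemma]\label{lem:cone}
Let $\cW$ be a finite union of $\Gamma$-orbits of walls. There is an integer $k_0$ with the following property. Choose finite-index subgroups $P_p\leq k_0\Gamma_p$, equivariantly in $p$, and let $K$ be the group that they generate. Then $\bar\Gamma=\Gamma/K$ acts properly and cocompactly on a $\mathrm{CAT}(-1/2)$ space $\bar X$, obtained by coning off the cusps of $\HH^n/K$, and the following hold.
\begin{enumerate}
\item The cone point defined by $p$ has stabiliser $\Gamma_p/P_p$. The action is free away from the cone points.
\item Each $w\in\cW$ defines a convex subset of $\bar X$, also called a wall, which is $w/(K\cap\Gamma_w)$ with its cusps coned off. Its stabiliser is the image of $\Gamma_w$ and acts cocompactly on it. Two walls of $\bar X$ meet if and only if they have lifts that touch. Distinct walls of a system have at most one common point, which is a cone point.
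\item A wall at distance less than $10\delta$ from a cone point passes through it. A wall $w$ through a cone point $p$ has a parallel $\Gamma_p$-translate, its \emph{antipode}, at distance at least $2\pi$ from $w$ in the link of $p$.
\item The group $\bar\Gamma$ is hyperbolic and virtually special.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $X_1$ be the complement of a $\Gamma$-invariant family of disjoint open horoballs centred at the rational points. Walls are dense among hyperplanes, and $X_1/\Gamma$ is compact. So, after adding finitely many orbits to $\cW$, every geodesic segment of length $1$ starting in $X_1$ crosses a wall of $\cW$ transversally.

Now choose an invariant family of smaller horoballs $B_p$. We require that $B_p$ be at distance more than $10\delta$ from $X_1$, from the other horoballs, and from the walls of $\cW$ not through $p$. The last condition can be met because these walls have integral normal vectors of bounded norm, whose non-zero products with integral vectors are bounded away from zero. Let $X_0$ be the complement of the open horoballs $B_p$.

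For large $k_0$ we have $K\cap\Gamma_p=P_p$ by Theorem~\ref{thm:osin}. The boundary of $X_0/K$ then consists of the flat tori $\partial B_p/P_p$. To such a torus, with metric $g$, we attach a cone with metric
\[
dr^2+f(r)^2g,\qquad f(r)=e^{-r_0}\bigl(e^r-\chi(r-r_0)e^{-r}\bigr),\qquad 0\leq r\leq r_0 .
\]
Here $\chi$ is a fixed smooth function equal to $1$ on $(-\infty,-2]$ and to $0$ near $0$. The sectional curvatures lie between $-f''/f$ and $-(f'/f)^2$, so they are at most $-1/2$ for a fixed large $r_0$. Near the apex we have the hyperbolic cone over the torus rescaled by $2e^{-r_0}$. This rescaled torus is the link. For large $k_0$ its injectivity radius is at least $\pi$. It is then $\mathrm{CAT}(1)$, and its cone is $\mathrm{CAT}(-1)$ by \cite[II.3.14]{BH}. The cones kill $\pi_1(X_0/K)=K$. Hence the resulting space $\bar X$ is simply connected and $\mathrm{CAT}(-1/2)$, and (1) holds.

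A wall $w$ through $p$ defines a subtorus of the link, and the quotient of the link by its direction is a circle. Take $k_0$ even and so large that all these circles have length at least $4\pi$. Since $P_p\leq 2\Gamma_p$, the parallel subtorus halfway round the circle comes from a $\Gamma_p$-translate of $w$. This is the antipode, and (3) follows.

A geodesic of length less than $\pi$ in the link with both ends on the union of two antipodal subtori lies in one of them. So each coned-off wall maps to $\bar X$ by a local isometry, which is an isometric embedding by \cite[II.4.14]{BH}. Distinct walls of a system are disjoint away from the cone points, so by convexity they share at most one point. This gives (2).

For (4), take the disjoint union of all the walls of $\bar X$, and join each wall to its antipode at each of its cone points. By the same argument, every component $Z$ of the result embeds in $\bar X$ as a convex set. The set $Z$ is locally two-sided, including at a cone point, where it cuts the link into two parts. As $\bar X$ is simply connected, $Z$ separates it. These sets form a locally finite invariant family, so their stabilisers act cocompactly and are quasiconvex.

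A geodesic line of $\bar X$ meets the image of $X_1$, because the complementary components are bounded. It therefore crosses some $Z$ transversally. By convexity its two rays diverge from $Z$, on opposite sides. Thus any two points of $\partial\bar X$ are separated by the limit set of a quasiconvex codimension-one subgroup. The criterion of Bergeron and Wise \cite[Theorem~1.4]{BW} says that a hyperbolic group with this property acts properly and cocompactly on a $\mathrm{CAT}(0)$ cube complex. Theorem~\ref{thm:agol} now applies.
\end{proof}

A finite-index subgroup of $\bar\Gamma$ defines a finite cover of $\HH^n/\Gamma$, by taking its preimage in $\Gamma$. If the subgroup is torsion-free, the cusp groups of this cover are exactly the $P_p$. In the next two lemmas $\bar X$ is as above, and $\cA\subset\cW$ is a system for $\Gamma$.

\begin{lemma}[Shadow Lemma]\label{lem:shadow}
Let $Z\subset\bar X$ be a $3\delta$-quasiconvex union of walls, and let $p$ be a cone point on $\cA$. Suppose that either none of the walls making up $Z$ passes through $p$, or exactly one does and it belongs to $\cA$. Then some wall of $\cA$ through $p$ is disjoint from $Z\setminus\{p\}$.
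\end{lemma}

\begin{proof}
Let $w,w'\in\cA$ be antipodal at $p$. Suppose first that $p\notin Z$. If $w$ and $w'$ both met $Z$, a geodesic between two such points would pass through $p$. This would give $d(p,Z)\leq3\delta$, contrary to Lemma~\ref{lem:cone}(3).

Now let $S$ be the wall of $Z$ through $p$. One of $w,w'$, say $w$, is at distance at least $\pi$ from $S$ in the link. Suppose that $x\in w\cap Z$ and $x\neq p$. Then $x\notin S$, so $d(p,x)\geq10\delta$. The point $y\in[p,x]$ at distance $4\delta$ from $p$ is within $3\delta$ of some $z\in Z$. As $d(p,z)\leq7\delta$, we have $z\in S$. But then $d(y,z)=d(y,p)+d(p,z)\geq 4\delta$, a contradiction.
\end{proof}

The following lemma is a ping-pong argument in the style of \cite{Gi,MP}, followed by separability.

\begin{lemma}[Localisation Lemma]\label{lem:local}
Let $G\leq\bar\Gamma$ have finite index, and let $H\leq G$ act cocompactly on a closed $\kappa$-quasiconvex set $Y\subset\bar X$. Let $\cB\subset\cA$ be an $H$-invariant set of walls, all of which meet $Y$. There are groups $H\leq H'\leq G'\leq G$, with $G'$ of finite index, such that the following hold for every group $G''$ between $H'$ and $G'$.
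\begin{enumerate}
\item The set $Y'=H'(Y\cup\bigcup\cB)$ is $(\kappa+3\delta)$-quasiconvex, and $H'$ acts cocompactly on it. Moreover $hY\cap Y=\emptyset$ for $h\in H'\setminus H$.
\item The walls of $G''\cB$ through any one point lie in a single translate $g\cB$ with $g\in G''$.
\item Two walls of $\cB$ in the same $G''$-orbit are in the same $H$-orbit.
\end{enumerate}
\end{lemma}

\begin{proof}
Recall that if two subgroups act cocompactly on closed sets $Y_1$ and $Y_2$, then their intersection acts cocompactly on $Y_1\cap N_r(Y_2)$, where $N_r$ denotes the closed $r$-neighbourhood. Write $G_w$ for the stabiliser of a wall $w$, and $\pi_w$ for the projection to $w$.

For distinct $w,w'\in\cA$ the group $G_w\cap G_{w'}$ is finite, since otherwise it would contain an element with an axis in $w\cap w'$. Hence $w\cap N_\delta(w')$ is bounded. There are only finitely many orbits of pairs for which this set is non-empty. It follows that the projections $\pi_w(w')$ have uniformly bounded diameter.

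For $w\in\cB$ put $H_w=H\cap G_w$. Let $E_w\subset w$ be the union of the projections of $Y$ and of the other walls of $\cB$. Since $w$ meets $Y$, the set $\pi_w(Y)$ lies within $\kappa+\delta$ of $Y$. The other walls of $\cB$ meet $Y$ and have bounded projections, so $E_w$ lies in an $H_w$-cocompact set. Consequently only finitely many double cosets $H_wgH_w$ in $G_w$ satisfy $d(gE_w,E_w)\leq3\delta$. The group $H_w$ is quasiconvex, hence separable. So there is a finite-index subgroup $J_w\leq G_w$ containing $H_w$ such that
\[
d(gE_w,E_w)>3\delta\qquad\text{for all } g\in J_w\setminus H_w .
\]
Choose $J_w$ for one wall in each of the finitely many $H$-orbits of $\cB$, and let $H'$ be generated by $H$ and these groups.

Consider the Bass--Serre tree of the amalgam of $H$ with the $J_w$ along the $H_w$. Its vertices are labelled by translates of $Y$ and by walls. The neighbours of a vertex labelled $hY$ correspond bijectively to the walls of $h\cB$. Take a reduced path with labels $Y_0,w_1,Y_1,\dots,w_s,Y_s$, where $s\geq1$. Let $E_i^-$ and $E_i^+$ be the translates of the sets $E_w$ in $w_i$ that belong to $Y_{i-1}$ and $Y_i$. They are more than $3\delta$ apart. Let $x$ lie in $Y_s$, or in a neighbouring wall other than $w_s$. We claim that $\pi_{w_i}(x)$ is within $\delta$ of $E_i^+$ for all $i$.

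This is clear for $i=s$. Assume it for $i+1$, and put $z=\pi_{w_i}(x)$. The projection of $z$ to $w_{i+1}$ lies in $E^-_{i+1}$, so it is more than $2\delta$ from that of $x$. Thus some point of $[x,z]$ is within $\delta$ of $w_{i+1}$. That point projects to $z$ in $w_i$. Hence $z$ is within $\delta$ of $\pi_{w_i}(w_{i+1})\subset E_i^+$, which proves the claim.

Let $x'$ be chosen similarly at the other end of the path. By symmetry, the projections of $x$ and $x'$ to each $w_i$ are more than $\delta$ apart. So $x\neq x'$, and $[x',x]$ passes within $\delta$ of each $w_i$. The union of $Y_i$ with its neighbouring walls is $(\kappa+2\delta)$-quasiconvex, and (1) follows. It also follows that distinct vertices of the tree carry distinct walls, and that two such walls can meet only if their vertices are at distance $2$. Vertices of a tree that are pairwise at distance $2$ have a common neighbour. This proves (2) and (3) for $H'$.

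By (1), the group $H'$ is quasiconvex, hence separable. Let $w$ be one of the chosen walls of $\cB$, and let $w'$ be a wall outside $H'w$. The elements of $G$ taking $w$ to $w'$ form finitely many cosets $gJ_w$, all disjoint from $H'$. So $w'\notin G'w$ for a suitable finite-index subgroup $G'\geq H'$. We impose this condition for finitely many $w'$ at once: for the other chosen walls of $\cB$, and for representatives of the $H'$-orbits of walls of $\cA\setminus H'\cB$ that meet a wall of $H'\cB$. Then (3) holds. Moreover every wall of $G'\cB$ meeting a wall of $\cB$ lies in $H'\cB$, so (2) follows from the case of $H'$.
\end{proof}

\section{Constructing a hypersurface that meets every cusp}\label{sec:slice}

\subsection{Re-gluing}\label{ssec:reglue}
Let $M$ be a disjoint union of finitely many manifolds $\HH^n/\Gamma$, each with the faces of a system. Suppose that we are given a groupoid of isometries between faces, called \emph{admissible}. The ends of the faces are called \emph{positions}, and they form a finite set $\Omega$. The faces cut each cusp that they meet into \emph{slabs}, whose sections are products of an $m$-torus and an interval. Following the co-orientation, the slab that starts at a position $x$ ends at a position $\sigma(x)$. This defines a permutation $\sigma$ of $\Omega$.

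Take $d$ copies of $M$. Let $\Phi_d$ be the group of permutations of $\Omega\times\{1,\dots,d\}$ obtained by permuting the faces through admissible isometries. Given such a permutation $\varphi$, cut along all faces and glue the negative side of each face to the positive side of its image. We call the result an \emph{assembly}. Its cusps that meet faces correspond to the cycles of $\varphi\sigma$.

Any gluing of the pieces along isometries of faces gives a complete manifold of finite volume. Indeed, choose the horospherical section of every slab so that its $m$-torus has the same small volume. These sections match under all gluing maps.

\begin{lemma}[Merging Lemma]\label{lem:merge}
Mark some of the slabs of $M$. Suppose that every orbit of $\langle\sigma,\Phi_1\rangle$ on $\Omega$ contains the start of a marked slab. Then there is an assembly in which every cycle contains a marked slab.
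\end{lemma}

\begin{proof}
Call a position of an assembly \emph{good} if its cycle contains a marked slab. We use two operations.

The first is \emph{stretching}. Let $r$ be the greatest length of a cycle, and let $\ell>r$ be a large prime. The $\ell$-fold cyclic cover dual to the union of the faces is again an assembly. Its faces have levels in $\Z/\ell$, each slab raises the level by one, and every cycle visits every level. From a lift of a good position one meets a marked slab within $r$ steps, both forwards and backwards.

The second is \emph{switching} two faces related by an admissible isometry. This interchanges their positive sides, by means of the isometry and its inverse.

Call a set $J$ of positions on a face $F$ of $M$ \emph{attainable} if some admissible isometry from $F$ to a face of some assembly sends $J$ to good positions. The start of a marked slab is attainable, and admissible isometries preserve attainability.

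Suppose that a position $x$ on $F$ is attainable. Stretch both the assembly in question and $M$, and switch a lift of the face in question with a lift of $F$. The position after $x$ in the stretched copy of $M$ is now preceded by a marked slab. So $\sigma(x)$ is attainable. By the hypothesis, every position is attainable.

Suppose next that $J$ and $J'$ are attainable on $F$. Stretch the two assemblies and switch lifts of the two faces. One of the new faces has its positive side from the first assembly and its negative side from the second. On it, the positions of $J$ are followed by marked slabs and those of $J'$ are preceded by marked slabs. So $J\cup J'$ is attainable.

Taking a disjoint union, we obtain an assembly that contains, for each face of $M$, an admissibly isometric face with only good positions. Stretch it by a very large prime. For each face $A$ at level $0$, choose such a face $A^*$ isometric to $A$, in such a way that the levels of the faces $A^*$ are more than $r$ apart and more than $r$ from $0$. Switch every $A$ with its $A^*$.

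Every old cycle visited level $0$, so every new cycle passes through a switched face. It therefore contains the $r$ slabs following, or the $r$ slabs preceding, a position of some $A^*$. One of these slabs is marked.
\end{proof}

\subsection{Adding a wall to a system}
To add a wall to a system we must remove the walls that touch it. The next lemma shows that, in a suitable cover, this leaves enough walls at every cusp.

\begin{lemma}[Exchange Lemma]\label{lem:exchange}
Let $\cS$ and $\cU$ be systems for $\Gamma$ with no hyperplane in common, and let $S\in\cU$. There is a finite-index subgroup $\Gamma'\leq\Gamma$ such that, if $\cR$ is the set of walls of $\cS$ touching a wall of $\Gamma'S$, then
\begin{enumerate}
\item every rational point on $\cS$ is on $(\cS\setminus\cR)\cup\Gamma'S$;
\item every rational point on $\cU$ but not on $\cS$ lies on a wall of $\cU\setminus\Gamma'S$ that touches no wall of $\cR$.
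\end{enumerate}
\end{lemma}

\begin{proof}
We work in a space $\bar X$ given by the Cone Lemma for $\cW=\cS\cup\cU$. Let $\cB$ be the set of walls of $\cS$ that meet $S$. Apply the Localisation Lemma to $Y=S$, its stabiliser in $\bar\Gamma$, and $\cB$. We obtain groups $H'\leq G_1$ and a $3\delta$-quasiconvex set $Y'$.

Let $\cB'$ consist of the walls of $H'S$ and the walls of $\cU$ that meet a wall of $H'\cB$. Apply the lemma again, inside $G_1$, to $H'$, $Y'$ and $\cB'$. This gives a finite-index subgroup $G_2$ with $H'\leq G_2\leq G_1$. Let $\Gamma'$ be its preimage, so that $\cR$ is the preimage of $G_2\cB$.

Let $p$ be a cone point on $\cS$ but not on $G_2S$. The walls of $G_2\cB$ through $p$ lie in one translate $g\cB$, so they all meet $gS$. By the Shadow Lemma, some wall of $\cS$ through $p$ misses $gS$. This proves (1).

Let $p$ be on $\cU$ but not on $\cS$. After translating $p$ by $G_2$, we may assume that the walls of $G_2\cB'$ through $p$ lie in $\cB'$. No wall of $H'\cB$ passes through $p$. At most one wall of $H'S$ does, by Lemma~\ref{lem:local}(1). The Shadow Lemma gives a wall $u\in\cU$ through $p$ that is disjoint from $Y'\setminus\{p\}$. Then $u\notin\cB'$, and so $u\notin G_2\cB'$. This proves (2).
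\end{proof}

\subsection{Proof of Proposition~\ref{prop:slice}}
We show that there are a group $\Gamma$ and a system $\cS$ for it such that every rational point is on $\cS$.

The group $O^+(q,\Z)$ has finitely many orbits of rational points. So there is a finite union $\mathcal V$ of orbits of rational unit vectors whose walls pass through all rational points. Say $\mathcal V\subset\frac1e\Z^{n+1}$. Let $\Gamma_0$ be the congruence subgroup of level $\ell$, where $\ell>2e$ is a multiple of $3$. If $v,v'\in\mathcal V$ are in the same $\Gamma_0$-orbit, then
\[
\langle v,v'\rangle=1-\tfrac12q(v-v')\in1+\tfrac{\ell^2}{2e^2}\Z ,
\]
so each $\Gamma_0$-orbit is a system. We keep just one orbit from each pair of opposite orbits. This gives systems $\cU_1,\dots,\cU_s$, no two with a hyperplane in common, such that every rational point is on one of them.

We argue by induction, starting from $\cS=\cU_1$. Suppose that $\cS\subset\cU_1\cup\dots\cup\cU_{i-1}$ is a system for some $\Gamma\leq\Gamma_0$, and put $\cU=\cU_i$. It suffices to find a system contained in $\cS\cup\cU$, for a finite-index subgroup of $\Gamma$, that passes through every rational point on $\cS$ or on $\cU$.

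For each cusp $c$ of $N=\HH^n/\Gamma$ that is on $\cU$ but not on $\cS$, choose a wall $S_c\in\cU$ through it. Let $\Gamma_c$ and $\cR_c$ be given by the Exchange Lemma. Let $\Gamma^*$ be a finite-index normal subgroup of $\Gamma$ contained in every $\Gamma_c$. Let $M$ consist of one copy of $\HH^n/\Gamma^*$ for each $c$, and one extra copy.

In the copy indexed by $c$, we \emph{select} the walls of the system $(\cS\setminus\cR_c)\cup\Gamma_cS_c$. The faces of this copy come from the walls of $\cU\setminus\Gamma_cS_c$ that touch no wall of $\cR_c$. In the extra copy we select $\cS$, and the faces come from all of $\cU$. The admissible isometries are those induced by $\Gamma$. The selected walls that cross a face are exactly the walls of $\cS$ that cross it. Hence every assembly is a finite cover of $N$, in which the selected walls fit together to form disjoint embedded hypersurfaces.

Mark a slab if it contains a selected wall or lies over a cusp of $N$ that is on $\cS$. Every position is admissibly equivalent to one in the extra copy. There $\sigma$ runs through all the ends of faces of $N$ in a given cusp. So the positions over one cusp of $N$ form a single orbit of $\langle\sigma,\Phi_1\rangle$. If this cusp $c$ is not on $\cS$, then in the copy indexed by $c$ the cusp met by $S_c$ over $c$ also meets a face, by Lemma~\ref{lem:exchange}(2). So every orbit contains the start of a marked slab. Take an assembly given by the Merging Lemma, and consider one of its cusps, lying over a cusp of $N$ that is on $\cS$ or on $\cU$.

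If it meets no face, it is a cusp of $M$. By Lemma~\ref{lem:exchange}(2) it lies over a cusp on $\cS$, and by (1) it meets selected walls. These are equally co-oriented.

Suppose that it meets a face and lies over a cusp on $\cS$. Its slabs come from cusps of $M$ that meet faces. No wall of $\cR_c$ passes through such a cusp, and therefore no wall of $\Gamma_cS_c$ does. So its selected walls are exactly those of $\cS$.

Finally, suppose that it meets a face and lies over a cusp not on $\cS$. Then its selected walls all belong to $\cU$, and there is at least one, since it contains a marked slab.

In all cases the selected walls in the cusp exist and are equally co-oriented. Any component of the assembly gives the required subgroup and system. \qed

\section{Constructing isometric faces}\label{sec:faces}

Let $D<\GL(m,\Z)$ be finite, and take $q_0$ to be $D$-invariant. Then $D$ is a subgroup of $O$ fixing $p_0$ and $v_0$. Let $u(a)$, for $a\in\Q^m$, be the rational translations fixing $p_0$ and $v_0$. They satisfy $su(a)s^{-1}=u(sa)$ for $s\in D$.

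Consider a cusp that meets faces. The translations of the cusp group parallel to the faces form a lattice $\Lambda\cong\Z^m$, which is also the fundamental group of each end of a face in that cusp. A \emph{frame} is an isomorphism $f\colon\Q^m\to\Lambda\otimes\Q$. The group $D$ acts freely on frames by precomposition, and its orbits are called \emph{frame classes}. Frames are carried along by coverings and by isometries between faces.

If every cusp is given a frame class, a \emph{framed position} is a position together with a frame in the class of its cusp. The permutation $\sigma$ acts on framed positions, leaving the frame unchanged.

\begin{prop}\label{prop:faces}
There is an oriented manifold $M$ with faces and admissible isometries, as in \S\ref{ssec:reglue}, with the following properties.
\begin{enumerate}
\item Every cusp meets a face and has a frame class. There is an integer $j$ such that $f(j\Z^m)=\Lambda$ for all these frames $f$. Admissible isometries preserve the frame classes.
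\item The group generated by $\sigma$ and $\Phi_1$ is transitive on framed positions.
\item There are distinct faces $A$ and $B$ such that exactly one slab runs from $A$ to $B$, and $A$ has at least two ends.
\end{enumerate}
\end{prop}

Admissible isometries are not required to preserve orientation. The proof occupies the rest of this section.

\subsection{Linking the cusps}
Take $\Gamma$ and $\cS$ from Section~\ref{sec:slice}, so that every cusp of $N=\HH^n/\Gamma$ is on $\cS$. Replace $\Gamma$ by the kernel of the mod $2$ intersection number with $\cS$. Then every cusp of $N$ meets at least two different faces.

Number the cusps of $N$. For the cusp $c$, choose $g_c\in O$ such that $p_c=g_cp_0$ represents $c$ and the wall $w_c=g_cv_0$ belongs to $\cS$. Give $c$ the class of the frame $f_c(a)=g_cu(a)g_c^{-1}$. For $s\in D$, the element $h=g_csg_1^{-1}$ takes $w_1$ to $w_c$, takes $p_1$ to $p_c$, and takes $f_1$ to $f_c\circ s$. We call these finitely many elements \emph{links}.

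We now list finitely many finite covers of $N$, whose faces are the lifts of the faces of $N$. Each face will be called \emph{ordinary}, \emph{special} or \emph{auxiliary}. An ordinary or special face comes with a covering map to a \emph{model}, which preserves frame classes. The model of an ordinary face is the face of $N$ below it. Cusps have the frame class lifted from $N$, unless they are declared \emph{exceptional}.

The first cover, $N_0$, is $N$ itself with all faces ordinary. The second, $N_1$, is $N$ with one face auxiliary and the others ordinary. There are two more covers for each link $h=g_csg_1^{-1}$. One is $N_h^-=\HH^n/(\Gamma\cap h^{-1}\Gamma h)$. In it the image $E_h$ of $w_1$ is special and is its own model, and the other faces are ordinary. In all these covers every cusp meets an ordinary face.

To define the other cover $N_h^+$, apply the Cone Lemma to $\Gamma\cap h\Gamma h^{-1}$ and $\cS$. Let $H$ be the stabiliser of the wall $w_c\subset\bar X$. Call a cone point of $w_c$ exceptional if it is not in $Hp_c$. Let $\cB$ consist of $w_c$ and all the walls of $\cS$ through these exceptional points. Apply the Localisation Lemma with $Y=w_c$, and let $N_h^+$ be the cover defined by $G'$.

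The image of $w_c$ in $N_h^+$ is special, with model $E_h$, and $h^{-1}$ induces an isometry onto the model. The other images of walls of $\cB$ are auxiliary. The remaining faces are ordinary.

By Lemma~\ref{lem:local}(2) and (3), at most one wall of $G'w_c$ passes through any cone point. So the ends of the special face lie in distinct cusps of $N^+_h$. All of these cusps except that of $p_c$ are declared exceptional, and we give them the frame classes transported from $E_h$. At $p_c$, the transported class already agrees with the one lifted from $N$. No ordinary face meets an exceptional cusp. Hence all the maps to models preserve frame classes.

We claim that every non-exceptional cusp of $N_h^+$ meets an ordinary face. Represent it by a cone point $p$ such that the walls of $G'\cB$ through $p$ lie in $\cB$. If $p\notin w_c$, the Shadow Lemma gives a wall of $\cS$ through $p$ that misses $w_c$, and so is not in $\cB$. If $p\in w_c$, then $w_c$ is the only wall of $\cB$ through $p$, because any other would meet $w_c$ both at $p$ and at an exceptional point. So the antipode of $w_c$ at $p$ is not in $\cB$. This proves the claim.

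In all further covers, faces and cusps inherit their types, models and frame classes.

\subsection{Matching the faces}
Apply the Cone Lemma to each cover on our list, with $\cW=\cS$. Choose $j$ so divisible that $f(j\Z^m)\leq k_0\Gamma_p$ at every cusp of every cover. Let $P_p$ be generated by $f(j\Z^m)$ and an element of $k_0\Gamma_p$ transverse to the faces. In each case choose a torsion-free finite-index subgroup $G\leq\bar\Gamma$, and pass to the cover that it defines. Now $f(j\Z^m)=\Lambda$ at every cusp, and this persists in covers defined by subgroups of $G$.

In the space $\bar X$ belonging to $N_1$, choose an ordinary wall $A$ that is followed, at one of its cone points, by an auxiliary wall $B$. Apply the Localisation Lemma to $Y=A$, its stabiliser $G_A$, and the set of all walls of $\cS$ meeting $A$, and replace $G$ by the resulting $G'$. By Lemma~\ref{lem:local}(3), the translates of $B$ that meet $A$ form one $G_A$-orbit. Each of them meets $A$ in a single point. So exactly one slab runs from the face $A$ to the face $B$ in the quotient.

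For a model $F$, let $\Delta_F$ be the quotient of $\pi_1F$ by the normal subgroup generated by the lattices $f(j\Z^m)$ at its ends. Let $w$ be a wall with model $F$. Since $w$ is convex and $G$ acts freely, $G_w$ is the fundamental group of the corresponding face with its cusps coned off. The cusp groups of this face are exactly the lattices $f(j\Z^m)$. So $G_w$ is a finite-index subgroup of $\Delta_F$.

As in the proof of Lemma~\ref{lem:local}, the stabilisers of distinct walls of $\cS$ have finite intersection, which is now trivial. So the groups $G_w$, one for each face, form a malnormal collection of quasiconvex subgroups of $G$. We apply Theorems~\ref{thm:osin} and~\ref{thm:msqt} to the ordinary and special faces. In the case of $N_1$ we also include $G_B$ in Theorem~\ref{thm:osin}, with the trivial normal subgroup.

For each model $F$, choose a finite-index normal subgroup $L_F\lhd\Delta_F$ that is properly contained in all the groups $G_w$ with model $F$, in all our covers, and is deep enough for both theorems. Let $Q$ be the quotient of $G$ by the normal closure of these subgroups $L_F\leq G_w$. Then $Q$ is hyperbolic and virtually special, and each finite group $G_w/L_F$ embeds in it.

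Choose a finite quotient of $Q$ in which all these finite groups embed, and pass to the regular cover that it defines. In the case of $N_1$ we impose one more condition. The group $G_B$ embeds in $Q$ as a peripheral subgroup, so it is quasiconvex and separable. It is torsion-free, so it meets the finite image of $G_A$ trivially. We choose the finite quotient so that the images of $G_A$ and $G_B$ still meet trivially.

Let $M$ be the disjoint union of the resulting covers. Each face with model $F$ is now isomorphic, as a cover of $F$, to the regular cover defined by $L_F$. The admissible isometries are the isomorphisms of covers of a model, together with the identity maps of the auxiliary faces. Property (1) holds.

For (2), note that framed positions over the same framed end of a model are related by an admissible isometry. In the cover of $N_0$, the permutation $\sigma$ runs through all the ends of faces of $N$ in a given cusp. So the framed positions on ordinary faces that lie over a given cusp $c$ and frame $f_c\circ s$ belong to one orbit, which we call $[c,s]$.

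Every non-exceptional cusp meets an ordinary face, so its framed positions lie in these orbits. Every exceptional cusp meets a special face, and is thereby related to a cusp over some $N_h^-$, which is not exceptional. Finally, the link $h=g_csg_1^{-1}$ relates $[1,1]$ to $[c,s]$, through the end $p_1$ of $E_h$. So there is only one orbit.

For (3), keep the names $A$ and $B$ for the faces of $M$ defined by these two walls. Any two slabs from $A$ to $B$ lie over the same slab of the previous cover. They therefore differ by a deck transformation that preserves both $A$ and $B$. Such a transformation lies in the images of $G_A$ and $G_B$, and so it is trivial. The face $A$ has at least two ends because $L_F\neq G_A$ and the cusps lift homeomorphically. \qed

\section{Constructing prescribed cusps by permutations}\label{sec:perm}

\subsection{Cobordisms and three-cycles}
We treat both cases of Theorem~\ref{thm:bundles} at once. In case (1), put $D^+=D$ and $\rho=1$. In case (2), put $D^+=D\cap\SL(m,\Z)$, and let $\rho\in D$ be an involution of determinant $-1$. The map $s\mapsto(s\rho)^2=s\cdot\rho s\rho$ induces a homomorphism from $D^+$ to its abelianisation. So the hypothesis provides $s\in D^+$ such that
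\begin{equation}\label{eq:s}
(s\rho)^2R_1\cdots R_k\in[D^+,D^+].
\end{equation}

Let $M$ be given by Proposition~\ref{prop:faces}, and let $\mathbf M=M\sqcup M'$, where $M'$ is a second copy of $M$. An isometry between faces of $\mathbf M$ is admissible if it is so for $M$. In case (2) we make three changes. We reverse the orientation of $M'$, and orient the faces by means of their co-orientations. We keep only the orientation-preserving admissible isometries. We also keep only the positively oriented frames.

Each frame of $M$ is positive in exactly one of $M$ and $M'$. So in both cases $D^+$ acts simply transitively on the frames at each position of $\mathbf M$, and Proposition~\ref{prop:faces}(2) holds for $\mathbf M$. From now on $\sigma$ and $\Phi_d$ refer to $\mathbf M$.

Let $\mathbf F$ be the union of the faces of $\mathbf M$, and let $V$ be $\mathbf M$ cut along $\mathbf F$. The boundary of $V$ consists of an incoming and an outgoing copy of $\mathbf F$. Every cusp of $V$ is a slab, running from an incoming position $x$ to the outgoing position $\sigma(x)$.

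Take $d$ copies of $\mathbf F$, and let $\sigma_i$ act as $\sigma$ on the $i$-th copy and trivially on the others. Let $\cG_d$ be the group of $D^+$-equivariant permutations of the framed positions generated by $\Phi_d$ and the $\sigma_i$.

Every $g\in\cG_d$ is \emph{realised} by a hyperbolic manifold with totally geodesic boundary, in the following sense. Its boundary consists of $d$ incoming and $d$ outgoing copies of $\mathbf F$, all its cusps are slabs from the incoming to the outgoing boundary, and these slabs transport framed positions according to $g$. To build it, start with $d$ copies of $V$. To multiply by $\sigma_i$, attach a further copy of $V$ to the $i$-th outgoing copy of $\mathbf F$. To multiply by an element of $\Phi_d$, relabel the outgoing boundary. Since $\cG_d$ is finite, these steps reach every element. In case (2) the resulting manifold is oriented.

Choose a reference frame $e_x$ at each position $x$. An equivariant permutation then has the form $e_x\mapsto e_{\pi(x)}t_x$, where $\pi$ is a permutation of the positions and the \emph{twists} $t_x$ lie in $D^+$.

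\begin{lemma}[Three-cycle Lemma]\label{lem:three}
Let $d\geq4$. The group $\cG_d$ contains every equivariant permutation for which $\pi$ is even and the product of the twists lies in $[D^+,D^+]$. Each of these is realised with $O(d)$ copies of $V$.
\end{lemma}

\begin{proof}
For frames $e_1,e_2,e_3$ at three distinct positions, let $c(e_1,e_2,e_3)$ be the equivariant permutation that cycles them and fixes the frames at all other positions.

Let $\alpha\in\Phi_d$ interchange the first and second copies of the face $A\subset M$. Let $\beta_0\in\Phi_d$ interchange the first and third copies of $B$, and put $\beta=\sigma_1^{-1}\beta_0\sigma_1$. By Proposition~\ref{prop:faces}(3), the supports of $\alpha$ and $\beta$ meet in the frames at exactly one position. If $e$ is such a frame, then
\[
\alpha\beta\alpha^{-1}\beta^{-1}=c(e,\alpha e,\beta e).
\]
The three frames lie in the first, second and third copies of $\mathbf F$. The group $\cG_d$ permutes the copies, and it acts transitively on the framed positions of each copy while fixing the other copies. So it contains $c(e_1,e_2,e_3)$ whenever the three frames lie in distinct copies.

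If $e_1$ and $e_2$ lie in the same copy, choose $e'$ and $e''$ in two different copies containing none of the $e_i$. Conjugation by $c(e_1,e',e'')$ replaces $e_1$ by $e'$. Doing this at most twice, we see that $\cG_d$ contains every $c(e_1,e_2,e_3)$. Each of these is a word of bounded length in generators that involve only four copies.

The three-cycles of reference frames give all even permutations $\pi$ with trivial twists. The element $c(e_1,e_2,e_3)^{-1}c(e_1,e_2t,e_3)$ has $\pi=1$, and its twists at the three positions are $(t,t^{-1},1)$. The commutator of $(t,t^{-1},1)$ and $(t',1,t'^{-1})$ is $([t,t'],1,1)$. Every element in the statement is therefore a product of $O(d)$ three-cycles.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:bundles}}
Let $d\geq\max(4,k)$. Let $a_1,\dots,a_r$ be the positions on $A$ in the first copy of $\mathbf F$, so that $r\geq2$. Let $a_1',\dots,a_r'$ be the corresponding positions on the face $A'\subset M'$. Choose the reference frames so that $e_{a_i'}=e_{a_i}\rho$.

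Given a manifold that realises an element of $\cG_d$, we close it up as follows. In the first copy, glue the outgoing $A$ to the outgoing $A'$, and the incoming $A$ to the incoming $A'$, by the identity map. Glue every other outgoing face to the corresponding incoming face. The result $W$ is a complete hyperbolic manifold of finite volume. In case (2) it is orientable, because the identity map from $A$ to $A'$ reverses orientation.

We now choose the element. For $2\leq i\leq k$, let $y_i$ be a position on $A$ in the $i$-th copy. The permutation $\pi$ fixes $y_2,\dots,y_k$ and $a_2,\dots,a_r$. It sends $a'_{i+1}$ to $a_i'$, with indices taken modulo $r$. It permutes all the remaining positions, including $a_1$, in a single cycle. The twist at $y_i$ is $R_i$. The twist at $a_2'$ is the element $s$ of \eqref{eq:s}. The twist at $\pi^{-1}(a_1)$ is $t=\rho s\rho R_1$. All other twists are trivial. By \eqref{eq:s}, the product of the twists lies in $[D^+,D^+]$.

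The position $y_i$ gives a cusp of $W$ whose section is a mapping torus with linear monodromy $R_i$. All the other slabs form a single cusp. Indeed, starting at the incoming $a_1$, we run through the long cycle of $\pi$ to the outgoing $a_1$. We cross to the outgoing $a_1'$, run backwards to the incoming $a_2'$, and cross to the incoming $a_2$. We continue in this way until we return to $a_1$. The frame $e_{a_1}$ becomes successively
\[
e_{a_1}t=e_{a_1'}\rho t,\qquad e_{a_2'}s^{-1}\rho t=e_{a_2}\rho s^{-1}\rho t=e_{a_2}R_1 ,
\]
and the later steps add no twist. So this cusp has monodromy $R_1$. By Proposition~\ref{prop:faces}(1), the sections of the $k$ cusps are $T_{R_1},\dots,T_{R_k}$.

If $\pi$ is even, the Three-cycle Lemma shows that our element lies in $\cG_d$. If $\pi$ is odd, we follow it by the equivariant permutation that interchanges $e_{a_1}$ and $e_{a'_1}$. This makes $\pi$ even and does not change the product of the twists. It only interchanges two outgoing ends that are then glued to each other. Since $\rho^2=1$, the gluing is symmetric in these two frames, and so the cusps keep their monodromies.

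Finally, every component of $W$ contains a cusp. The face through $y_i$ has another end, which lies in the long cusp. Hence $W$ is connected. \qed

\subsection{Proof of Theorem~\ref{thm:count}}
As in \cite{BGLM,CK}, the lower bound comes from the subgroups of a free group.

Every component of $V$ has an outgoing face. The component that follows $A$ has at least two, by Proposition~\ref{prop:faces}(3). So $\mathbf F$ has more components than $V$. Glue sufficiently many copies of $V$ end to end. The dual graph then has more edges than vertices, so the fundamental group of some component $V_0$ maps onto the free group of rank two through that of its dual graph.

This free group has at least $d!$ subgroups of index $d$. Each defines a connected $d$-fold cover $V_\tau$ of $V_0$, with a base piece. Add trivial $d$-fold covers of the other components. The resulting manifold realises an element of $\cG_d$, whose inverse is realised with $O(d)$ copies of $V$. We follow it by that inverse, and then by the element used above. Closing up gives a manifold $W_\tau$ as in Theorem~\ref{thm:bundles}, of volume $O(d)$, in which the interior of $V_\tau$ is embedded.

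It remains to bound the number of $\tau$ that give the same manifold $W$. Let $V_*$ be the interior of the base piece. An isometric embedding of $V_*$ in $W$ determines a conjugate of $\pi_1W$ in the isometry group of $\HH^n$. The subgroup $\pi_1V_\tau$ is the intersection of this conjugate with $\pi_1V_0$. So it suffices to count embeddings of $V_*$.

Fix a point of $V_*$ and loops at that point that generate $\pi_1V_*$. Under any embedding the point lands in the $\varepsilon$-thick part of $W$, for a fixed $\varepsilon>0$. This part has an $\varepsilon$-net of size $O(d)$, and at each point of the net there are boundedly many homotopy classes of loops of any given length or less. Hence there are $O(d)$ possible homomorphisms $\pi_1V_*\to\pi_1W$, up to conjugacy. The limit set of $\pi_1V_*$ contains the boundaries of two distinct walls, so its centraliser is trivial, and the homomorphism determines the embedding.

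We thus obtain at least $d!/O(d)$ isometry classes of volume $O(d)$, for every large $d$. \qed

\subsection{Proof of Theorem~\ref{thm:prime}}
By Reiner's theorem \cite{Re}, a lattice with an action of $\Z/p$ is a direct sum of trivial lattices $\Z$, ideals of $\Z[\zeta_p]$, and lattices of rank $p$. Only the trivial summands have non-zero second cohomology. The extension class of $\pi_1F$ is non-zero, so it is non-zero on some trivial summand. Projection to this summand extends to a homomorphism $\pi_1F\to\frac1p\Z$ whose kernel $\Lambda$ consists of translations. Thus $F=T_R$ for an automorphism $R$ of $\Lambda$ of order $p$ and determinant $1$; compare \cite{Ch}. We apply Theorem~\ref{thm:bundles} with $k=1$.

Let $p$ be odd, and write $R^{1/2}=R^{(p+1)/2}$. Since $R$ is a square, $F$ bounds geometrically. We turn to orientability. If $\Lambda$ has a summand of odd rank, let $\rho$ be $-1$ on this summand and the identity on the others. Then $R=(R^{1/2}\rho)^2$, and case (2) applies with $D=\langle R,\rho\rangle$.

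Otherwise $\Lambda\cong\Z[\zeta_p]^{a-1}\oplus I$ for an ideal $I$, and $\dim F=a(p-1)+1$. The lattice $\Z[\zeta_p]$ is the root lattice $A_{p-1}$, on which the symmetric group $S_p$ acts, with $R$ acting as a $p$-cycle. There are three cases to consider.
\begin{itemize}
\item Suppose that $p\geq5$ and $I$ is principal, as it always is for $p\leq19$. Take $D=S_p^{\,a}$. The squares of odd permutations generate the alternating group, which contains the $p$-cycles.
\item Suppose that $p\geq5$ and $a\geq2$. Take $D=S_p^{\,a-1}\times\langle R|_I\rangle$. The free summands are treated as before, and $R|_I$ is the square of the product of $(R|_I)^{1/2}$ with a transposition.
\item Suppose that $p=3$ and $a\geq2$. Take $D=S_3^{\,a}$. A $3$-cycle in one factor is the square of the product of its inverse with a transposition in another factor.
\end{itemize}
In each case $D$ contains a reflection, and case (2) of Theorem~\ref{thm:bundles} applies. As $a=1$ only if $\dim F=p$, this finishes the proof for odd $p$.

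Let $p=2$. Then $\Lambda$ is a sum of trivial lattices, sign lattices $\Z^-$, and regular lattices $\Z[\Z/2]$. Since $\det R=1$, the non-trivial summands can be paired. On each pair, $R$ is the square of an automorphism $J$ of order $4$:
\begin{itemize}
\item on $\Z^-\oplus\Z^-$, it is a quarter turn of the square lattice;
\item on $\Z[\Z/2]\oplus\Z[\Z/2]\cong\Z^4$, it is a $4$-cycle of the coordinates;
\item on $\Z^-\oplus\Z[\Z/2]\cong\Z^4/\Z(1,1,1,1)$, it is induced by the same $4$-cycle.
\end{itemize}
Let $D$ be the product of the symmetry group of the square for each pair of the first kind, of $S_4$ for each other pair, and of $\{\pm1\}$ for each trivial summand. Then $R$ is a square in $D$, so $F$ bounds geometrically.

Every factor of $D$ contains a reflection. The $4$-cycles have determinant $-1$. A quarter turn can be multiplied by a reflection from another factor without changing its square. So case (2) applies unless $\Lambda=\Z^-\oplus\Z^-$. In that case $F$ is the half-turn $3$-manifold, which is the cusp section of an orientable one-cusped manifold by \cite{KS}. \qed

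\end{document}
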